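```latex
\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\imu}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\av}[1]{[\![#1]\!]}
\newcommand{\jb}[1]{\langle #1\rangle}
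\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Almost sure scattering below $L^2$]{Almost sure scattering for the
energy-critical cubic wave equation below $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Nonlinear wave equation, random initial data, Wick renormalization,
almost sure scattering}

\begin{abstract}
We consider the defocusing energy-critical wave equation on $\R^4$ with large
Gaussian data of negative Sobolev regularity, for which the nonlinearity has to
be Wick ordered. We prove that there is $s_0<0$ such that, for compactly
supported Gaussian data of regularity $s>s_0$ plus arbitrary data of finite
energy, the renormalized equation almost surely has a unique global solution,
and that this solution scatters. No symmetry, smallness or invariant measure is
used. We also construct global solutions below $L^2$ on $\T^3$ and $\T^4$. The
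proof combines a tail bound for the potential energy, derived from compensated
integrability of the stress-energy tensor, with a direction-dependent phase
correction of the random wave.
\end{abstract}

\maketitle

\section{Introduction and main result}

The subject of this article is the defocusing cubic wave equation
\begin{equation}\label{eq:NLW}
 -\partial_t^2u+\Delta u=u^3\qquad\text{on }\R\times\R^4 .
\end{equation}
Its conserved energy
\[
 \cE(u(t))=\int_{\R^4}\frac12|\partial_tu|^2+\frac12|\nabla u|^2+\frac14u^4\dd x
\]
is unchanged by the scaling of the equation. Data in the energy space
$\dot H^1\times L^2$ lead to global solutions which scatter \cite{SS,BG,Na}.
In $H^s\times H^{s-1}$ with $s<1$ the problem is ill-posed \cite{CCT}, and one
asks how much of the global theory survives for random data. We show that
global existence and scattering survive past $s=0$, where the solution ceases
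to be a function.

\subsection{Randomization}
The large data theory for \eqref{eq:NLW} with random data goes back to Burq and
Tzvetkov \cite{BT}, who proved almost sure global wellposedness of the cubic
equation on $\T^3$ for $s\ge0$. In four dimensions, global existence for $s>0$
is due to Pocovnicu \cite{Po} on $\R^4$ and to Oh and Pocovnicu \cite{OP} on
$\T^4$. Dodson, L\"uhrmann and Mendelson \cite{DLM1,DLM2} obtained almost sure
scattering for randomized radial data, first for $s>\frac12$ and then for
$s>0$. Without symmetry, scattering was proved by Bringmann \cite{Br1} for
$s>\frac{11}{12}$ and by Spitz \cite{Sp} for $s>\frac56$, in each case for a
suitable refinement of the Wiener randomization.

All these works write $u=F+v$, where $F$ is the random free wave, and control
the energy of $v$. The basic inequality is
\begin{equation}\label{eq:Gronwall}
 \frac{\mathrm d}{\mathrm dt}\cE(v)\lesssim\|F\|_{L^\infty_x}\,\cE(v)
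 +\text{lower order terms},
\end{equation}
and the main step in \cite{Sp} is to show that $F\in L^1_tL^\infty_x$. For
$s<0$ the wave $F$ is only a distribution and $v$ has infinite energy. Even if
all frequencies above a power of the energy could be discarded,
\eqref{eq:Gronwall} would turn into $\cE'\lesssim\cE^{1+C|s|}$, which does not
prevent blow-up.

Below $L^2$ there is a substantial local theory for renormalized equations. In
particular, Oh, Pocovnicu and Tzvetkov \cite{OPT} treat the cubic equation on
$\T^3$ for $s>-\frac14$. Global results are available when an invariant measure
can be used, as in \cite{Bo,BDNY}; they are then tied to that measure. In two
dimensions, where space-time white noise produces only a logarithmic
divergence, Gubinelli, Koch, Oh and Tolomeo \cite{GKOT} succeeded with an
energy method. We are not aware of an earlier energy method for the wave
equation that tolerates a power divergence, nor of an earlier large data global
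result for \eqref{eq:NLW} with random data that require renormalization.

\subsection{Gaussian data and renormalization}

\begin{de}\label{de:data}
A pair $f^\om=(f_0^\om,f_1^\om)$ of real, centered, jointly Gaussian random
distributions on $\R^4$ is a \emph{Gaussian datum of regularity $s$} if it is
supported in a fixed ball $\{|x|\le R\}$ and
\begin{equation}\label{eq:cov}
 \EE|\jb{f_0^\om,\phi}|^2\le C\|\phi\|_{H^{-2-s}}^2,\qquad
 \EE|\jb{f_1^\om,\phi}|^2\le C\|\phi\|_{H^{-1-s}}^2
\end{equation}
for some $C$ and all test functions $\phi$.
\end{de}

The model case is
$f^\om=\chi\cdot(\jb\nabla^{-2-s}\xi_0,\jb\nabla^{-1-s}\xi_1)$ with independent
white noises $\xi_0,\xi_1$ and $0\neq\chi\in C_c^\infty$ of any size. Almost
surely this pair lies in $H^{s'}\times H^{s'-1}$ exactly for $s'<s$.

Let $S(t)(a_0,a_1)=\cos(t|\nabla|)a_0+|\nabla|^{-1}\sin(t|\nabla|)a_1$. Fix
$\varrho\in C_c^\infty(\{|x|<1\})$ with integral one and put
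$\varrho_\delta=\delta^{-4}\varrho(\cdot/\delta)$ for $0<\delta\le1$. We set
\[
 F=S(t)f^\om,\qquad F_\delta=\varrho_\delta*F,\qquad
 \sigma_\delta(t,x)=\EE F_\delta(t,x)^2 .
\]
In the model case with $s<0$, the variance $\sigma_\delta$ diverges like
$\delta^{2s}$. With $\Box=\partial_t^2-\Delta$, the Wick ordered version of
\eqref{eq:NLW} is
\begin{equation}\label{eq:Wick}
 \Box u_\delta+u_\delta^3-3\sigma_\delta u_\delta=0,\qquad
 (u_\delta,\partial_tu_\delta)(0)=(v_0,v_1)+\varrho_\delta*f^\om .
\end{equation}
The difference $v_\delta=u_\delta-F_\delta$ solves the forced equation
\begin{equation}\label{eq:forced}
 \Box v+v^3+G_1v^2+G_2v+G_3=0,\qquad (v,\partial_tv)(0)=(v_0,v_1),
\end{equation}
with the coefficients
\[
 G_{1,\delta}=3F_\delta,\qquad G_{2,\delta}=3(F_\delta^2-\sigma_\delta),\qquad
 G_{3,\delta}=F_\delta^3-3\sigma_\delta F_\delta .
\]
As $\delta\to0$ these converge to distributions $G_j$ which do not depend on
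$\varrho$ (Lemma~\ref{lem:Wick}). We call $u=F+v$ a solution of the
\emph{renormalized equation} if $v$ solves \eqref{eq:forced} with these limits.

\subsection{Main result}
Write $\partial=(\partial_t,\nabla)$. Let $\cX_T$ be the space of all
$v\in L^5([-T,T]\times\R^4)$ with $\partial v\in C([-T,T],H^{-1/2})$. The
products in \eqref{eq:forced} are well defined for $v\in\cX_T$ by
Lemma~\ref{lem:product}.

\begin{thm}\label{thm:main}
There is an absolute constant $s_0<0$ with the following property. Let $s>s_0$,
let $f^\om$ be a Gaussian datum of regularity $s$, and let
$(v_0,v_1)\in\dot H^1(\R^4)\times L^2(\R^4)$.
\begin{enumerate}
\item Almost surely the renormalized equation has a global solution $u=F+v$,
and $v$ is the only solution of \eqref{eq:forced} in $\cX_T$ for every $T>0$.
\item Almost surely $v\in L^3(\R,L^6(\R^4))$, and $u$ scatters: there are
$v^\pm=(v_0^\pm,v_1^\pm)$ with $\nabla v_0^\pm,v_1^\pm\in H^{-1/2}$ such that
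\[
 \lim_{t\to\pm\infty}\big\|\partial\big(u(t)-S(t)(f^\om+v^\pm)\big)
 \big\|_{H^{-1/2}}=0 .
\]
\item The solutions of \eqref{eq:Wick} are global, and
$\sup_{|t|\le T}\|v_\delta(t)-v(t)\|_{H^{1/2}}\to0$ in probability as
$\delta\to0$, for every $T>0$.
\end{enumerate}
\end{thm}

The method also crosses the threshold $s=0$ in the periodic problems of
\cite{BT,OP,OPT}.

\begin{thm}\label{thm:torus}
After increasing $s_0<0$ if necessary, the following holds for $d\in\{3,4\}$
and $s>s_0$. Let
$f^\om=(\jb\nabla^{-d/2-s}\xi_0,\jb\nabla^{1-d/2-s}\xi_1)$ with independent
white noises on $\T^d$, and let $(v_0,v_1)\in H^1(\T^d)\times L^2(\T^d)$.
Define $F_\delta,\sigma_\delta,u_\delta$ as above, with a mollifier on $\R^d$.
Then $u_\delta-F_\delta$ converges in probability in
$C([-T,T],H^{1/2}(\T^d))$, for every $T$, to a global solution of
\eqref{eq:forced}.
\end{thm}

\begin{rem}
The number $|s_0|$ produced by the proof is very small, and we do not compute
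it. Condition \eqref{eq:cov} requires that the randomness does not concentrate
in few directions. It plays the role of the angular randomization in \cite{Sp},
and the Wiener randomization of an arbitrary function in $H^s$ is not covered.
For the data of Definition~\ref{de:data} with $s>0$ one has
$F\in L^1_tL^\infty_x$, so that the argument of \cite{Sp} applies. The content
of Theorem~\ref{thm:main} lies in the range $s\le0$.
\end{rem}

We describe the proof. Suppose that the regular part $w$ of the solution has
energy $E\gg1$. Frequencies of $F$ somewhat below $E^{1/2}$ can be absorbed in
$w$. The higher ones move in the potential $3w^2$, and we have to gain a power
of $E$ over the bound for this interaction in \eqref{eq:Gronwall}. There are
two steps.

The first is deterministic. Proposition~\ref{prop:tail} shows that, on average
in time, only a power-small fraction of the potential energy is carried by
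amplitudes a power above $E^{1/4}$. After mollification, the stress-energy
tensor is positive up to an acceptable error, and Serre's compensated
integrability \cite{Se1,Se2} rules out concentration down to the scale
$E^{-1/4}$. Smaller scales are treated by an interaction functional in the
spirit of \cite{CKSTT} (see \cite{DL} for the wave equation), evaluated at two
different times, and by Widman's hole filling \cite{Wi}.

Because $E^{1/4}\ll E^{1/2}$, the rest of the potential varies slowly compared
with the random wave. In the second step we remove it by multiplying each
directional piece of $F$ by a real phase. The phase solves a \emph{damped}
transport equation. The damping supplies the regularity needed for geometric
optics, and the error it causes is small on average over the directions, as in
velocity averaging \cite{GLPS}. Direction-dependent phases were used for the
Maxwell--Klein--Gordon system in \cite{RT}. Adapting the random wave to the low
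frequencies of the solution is an idea of \cite{Br2,DNY}, and our treatment of
very high frequencies is a simple paracontrolled ansatz, cf.\ \cite{GKO}. These
steps control the solution for a time that is a small power of $E$. Afterwards
the $L^1_tL^\infty_x$ decay takes over, as in \cite{Sp}.

Section~\ref{sec:prelim} contains notation and known results.
Section~\ref{sec:tail} proves the bound on the potential energy and
Section~\ref{sec:prob} the probabilistic estimates. Both theorems are proved in
Section~\ref{sec:scatter}.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection*{Symbols and multipliers}
Let $P_{\le\Lambda}=1-P_{>\Lambda}$ be a smooth radial multiplier with symbol
equal to one for $|\xi|\le\Lambda$ and to zero for $|\xi|\ge2\Lambda$. The
letter $M$ denotes a dyadic number $\ge1$. We put $P_1=P_{\le1}$ and
$P_M=P_{\le M}-P_{\le M/2}$ for $M\ge2$, and write $\chi_M$ for the symbol of
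$P_M$. Further, $\|\cdot\|_p$ is the norm of $L^p_x$, and
$\Delta_ya=a(\cdot+y)-a$. Repeated indices are summed.

\subsection*{Deterministic estimates}
For $E>0$, let $\cW(E)$ be the set of solutions $w\in L^3(\R,L^6)$, with
$(w,\partial_tw)\in C(\R,\dot H^1\times L^2)$, of
\begin{equation}\label{eq:W}
 \Box w+w^3=g\quad\text{on }\R\times\R^4,\qquad\text{where }
 \cE(w(0))+\|g\|_{L^1_tL^2_x}^2\le E .
\end{equation}
This class is invariant under $w\mapsto\lambda w(\lambda\,\cdot)$.

\begin{lem}\label{lem:det}
For all data and forcing terms as in \eqref{eq:W} there is a unique solution
$w\in\cW(E)$. It obeys finite speed of propagation, $\cE(w(t))\le2E$, and
$\|w\|_{L^3_tL^6_x}+\|w\|_{L^5_{t,x}}\le C(E)$.
\end{lem}

\begin{proof}
The energy identity gives
$\cE(w(t))^{1/2}\le\cE(w(0))^{1/2}+\|g\|_{L^1_tL^2_x}$. For $g=0$ the lemma is
the theory of \cite{SS,BG,Na}. In general, divide $\R$ into $C(E)$ intervals on
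which $\|g\|_{L^1_tL^2_x}$ is small in terms of $E$, and use the long-time
perturbation lemma (see e.g.\ \cite{Po}) on each of them.
\end{proof}

\begin{thm}[Serre \cite{Se1,Se2}]\label{thm:Serre}
If $\mathsf A$ is a smooth compactly supported field of symmetric positive
semidefinite $n\times n$ matrices on $\R^n$, with row-wise divergence
$\operatorname{Div}\mathsf A$, then
\[
 \int_{\R^n}(\det\mathsf A)^{\frac1{n-1}}
 \le C_n\|\operatorname{Div}\mathsf A\|_{L^1}^{\frac n{n-1}} .
\]
\end{thm}

On intervals $I\ni t_0$ of length at most one, we use the Strichartz estimate
\begin{equation}\label{eq:Str}
 \|b\|_{L^{10/3}_{t,x}}+\|(b,\partial_tb)\|_{L^\infty_t(H^{1/2}\times H^{-1/2})}
 \lesssim\|(b,\partial_tb)(t_0)\|_{H^{1/2}\times H^{-1/2}}
 +\|\Box b\|_{L^{10/7}_{t,x}+L^1_tH^{-1/2}} .
\end{equation}
This estimate and the next lemma hold on both $\R^3$ and $\R^4$.

\begin{lem}\label{lem:product}
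We have
\[
 \|Gab\|_{H^{-1/2}}\lesssim\|G\|_{B^{-1/20}_{\infty,\infty}}
 \big(\|a\|_5+\|\nabla a\|_{H^{-1/2}}\big)\big(\|b\|_{10/3}+\|b\|_{H^{1/2}}\big).
\]
\end{lem}

\begin{proof}
Normalize both brackets to one. For $|y|\le1$ we have
$\|\Delta_ya\|_2+\|\Delta_yb\|_2\lesssim|y|^{1/2}$. By H\"older's inequality
and interpolation, $\|ab\|_{9/5}\lesssim1$ and
\[
 \|\Delta_y(ab)\|_{9/5}\le\|\Delta_ya\|_{90/23}\|b\|_{10/3}
 +\|a\|_5\|\Delta_yb\|_{45/16}\lesssim|y|^{5/54}.
\]
Thus $ab\in B^{5/54}_{9/5,\infty}$. Since $\frac5{54}>\frac1{20}$, the
paraproduct estimates \cite[Chapter 2]{BCD} give
$Gab\in B^{-1/20}_{9/5,\infty}\subset H^{-1/2}$.
\end{proof}

If $G$ has compact support, we can insert a cutoff $\chi$ that equals one near
the support. The lemma then defines $Gv^2=Gv(\chi v)$ and $Gv=Gv\chi$.

\section{A tail bound for the potential energy}\label{sec:tail}

\begin{prop}\label{prop:tail}
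There is an absolute constant $c\in(0,1)$ such that
\[
 \int_0^1\int_{\{|w|>K\}}w^4\dd x\dd t\lesssim E\Big(\frac{E^{1/4}}K\Big)^{c}
\]
for all $E\ge1$, $K>0$ and $w\in\cW(E)$.
\end{prop}

The amplitude $E^{1/4}$ cannot be lowered, as one sees from data which are
constant on a large ball. All constants in this section are absolute.

Let $w\in\cW(E)$, write $w_j=\partial_jw$, and put
$\cL=\frac12w_t^2-\frac12|\nabla w|^2-\frac14w^4$. The stress-energy tensor is
the symmetric $5\times5$ matrix $\mathsf T$ with entries
\[
 \mathsf T^{00}=e=w_t^2-\cL,\qquad \mathsf T^{0j}=p^j=-w_tw_j,\qquad
 \mathsf T^{jk}=w_jw_k+\delta_{jk}\cL .
\]
Here $e$ is the energy density. In the sense of distributions,
\begin{gather}
 \partial_te+\partial_jp^j=gw_t,\qquad
 \partial_tp^j+\partial_k\mathsf T^{jk}=-gw_j,\label{eq:cons}\\
 \cL=\tfrac14w^4+q,\qquad\text{where } q=\tfrac14\Box(w^2)-\tfrac12wg .
 \label{eq:lag}
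\end{gather}
In particular $|q|\le2e$. We also use the dominant energy condition in
integrated form. Let $|\vartheta|\le1$ and $|t-t'|\le\rho$, and let
$\Omega_\rho$ be the $\rho$-neighborhood of a ball or annulus $\Omega$. Then
\begin{equation}\label{eq:DEC}
 \int_\Omega(e-\vartheta\cdot p)(t')\dd x\le
 \int_{\Omega_\rho}(e-\vartheta\cdot p)(t)\dd x
 +2\int_{t-\rho}^{t+\rho}\int_{\Omega_\rho}|g||\partial w|\dd x\dd\tau .
\end{equation}

The first lemma gives decay in the scale, at the cost of a power of $E$.

\begin{lem}\label{lem:pairs}
There is $\alpha\in(0,\frac12)$ such that for all $E>0$, $w\in\cW(E)$ and
$0<r\le1$,
\[
 \int_0^1\iint_{|x-x'|\le r}e(t,x)\,w^4(t,x')\dd x\dd x'\dd t\lesssim r^\alpha E^2 .
\]
\end{lem}

\begin{proof}
Unprimed functions are evaluated at $(t,x)$ and primed ones at $(t',x')$, and
$z=x-x'$.

\emph{Step 1: Algebra.} Put
\[
 \cB=ee'-p\cdot p',\qquad
 \cB^{jk}=e\mathsf T'^{jk}+e'\mathsf T^{jk}-p^jp'^k-p^kp'^j,\qquad
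 n=w_t\nabla w'-w_t'\nabla w .
\]
We have $\cB=e(e'-\vartheta\cdot p')$ with $\vartheta=p/e$ and
$|\vartheta|\le1$. Let $\nabla_\perp$ be the gradient along a three-dimensional
subspace orthogonal to $\vartheta$. Then
\begin{equation}\label{eq:B}
 \cB\ge\tfrac14ew'^4,\qquad\cB\ge\tfrac14e'w^4,\qquad
 \cB\ge\tfrac12e|\nabla_\perp w'|^2,\qquad\cB\ge\tfrac14|n|^2 .
\end{equation}
For the last inequality, drop the quartic terms from $e$ and $e'$. What remains
of $4\cB-|n|^2$ is
$w_t^2w_t'^2+|\nabla w|^2|\nabla w'|^2-2w_tw_t'\nabla w\cdot\nabla w'\ge0$.
Inserting the definitions gives
\begin{equation}\label{eq:Bjk}
 \cB^{jk}=n^jn^k+\cL'(\delta_{jk}e-w_jw_k)+\cL(\delta_{jk}e'-w'_jw'_k).
\end{equation}
Moreover $\mathsf T^{jj}=e+\frac14w^4+3q$, and therefore
\begin{equation}\label{eq:trace}
 \cB^{jj}\ge2\cB+3(eq'+e'q).
\end{equation}

\emph{Step 2: The interaction identity.} Let $0<\rho\le1$. Choose smooth even
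functions $a(z)$, $\phi(z)\ge0$ and $k(t)\ge0$, each a rescaling of a fixed
function, as follows. The functions $a$ and $\phi$ are supported in
$|z|\le5\rho$, with $a=\frac12|z|^2$ and $\phi=1$ for $|z|\le4\rho$. The
function $k$ is supported in $|t|\le\rho$ and has integral one. Write
\[
 \av U=\int_0^1\int_\R k(t-t')\iint U\dd x\dd x'\dd t'\dd t .
\]
For fixed $t-t'$, the function
$\mathcal M(t)=\iint\partial_ja(z)(p^je'-ep'^j)\dd x\dd x'$ is $O(\rho E^2)$. By
\eqref{eq:cons},
\[
 \frac{\mathrm d\mathcal M}{\mathrm dt}=\iint\partial_j\partial_ka\,\cB^{jk}\dd x\dd x'
 +O\big(\rho E^{3/2}(\|g(t)\|_2+\|g(t')\|_2)\big).
\]
Hence $|\av{\partial_j\partial_ka\,\cB^{jk}}|\lesssim\rho E^2$. We split
$\partial_j\partial_ka=\phi\delta_{jk}+b_{jk}$, so that $b_{jk}$ is bounded and
supported in $4\rho\le|z|\le5\rho$. Apply \eqref{eq:trace} to the first part,
and \eqref{eq:Bjk}, \eqref{eq:lag} and \eqref{eq:B} to the second. This yields
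\begin{equation}\label{eq:twotime}
 \av{\one_{|z|\le4\rho}\cB}\lesssim\av{\one_{4\rho\le|z|\le5\rho}\cB}
 +|\av{q'\Sigma}|+|\av{q\Sigma'}|+\rho E^2,
\end{equation}
where $\Sigma=3\phi e+b_{jk}(\delta_{jk}e-w_jw_k)$, and $\Sigma'$ is the same
expression with primed fields. Replacing the condition $t\in[0,1]$ by
$t'\in[0,1]$ costs $O(\rho E^2)$. So by symmetry
$\av{q\Sigma'}=\av{q'\Sigma}+O(\rho E^2)$.

In $\av{q'\Sigma}$ we insert \eqref{eq:lag} and integrate by parts in
$(t',x')$. The derivatives fall only on $k$, $\phi$ and $b_{jk}$. This is the
reason for using two times. Hardy's inequality gives
$\int_{|z|\le6\rho}w'^2\dd x'\lesssim\rho^2E$, so the term $w'g'$ contributes
$O(\rho E^2)$. We obtain
\begin{equation}\label{eq:qterm}
 |\av{q'\Sigma}|\lesssim\rho^{-3}\int_0^1\int_{t-\rho}^{t+\rho}
 \iint_{|z|\le5\rho}e\,w'^2\dd x\dd x'\dd t'\dd t+\rho E^2 .
\end{equation}

\emph{Step 3: Return to equal times.} With $t'=t$, define
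\[
 \nu(\rho)=\int_0^1\iint_{|z|\le\rho}\cB\dd x\dd x'\dd t,\qquad
 h(\rho)=\rho^{-2}\int_0^1\iint_{|z|\le\rho}e\,w'^2\dd x\dd x'\dd t .
\]
For fixed $(t,x)$, apply \eqref{eq:DEC} in the variable $x'$ with
$\vartheta=p/e$. Up to errors $O(\rho E^2)$, the left-hand side of
\eqref{eq:twotime} is at least $\nu(3\rho)$, and the first term on the right is
at most $\nu(6\rho)-\nu(3\rho)$. In \eqref{eq:qterm} we instead fix $(t',x')$
and move $e$ to time $t'$, using \eqref{eq:DEC} with $\vartheta=0$. By Fubini's
theorem and the Hardy bound above, the error is again $O(\rho E^2)$. After
renaming $3\rho$ as $\rho$, we have
\begin{equation}\label{eq:hole}
 \nu(\rho)\lesssim\nu(2\rho)-\nu(\rho)+h(2\rho)+\rho E^2\qquad(0<\rho\le1).
\end{equation}

\emph{Step 4: Summation.} Let $\varpi=(r^2+|z|^2)^{1/2}$, $0<\alpha<\frac12$,
and, at equal times,
$I=\int_0^1\iint\varpi^{-\alpha}\cB\dd x\dd x'\dd t<\infty$. If $y$ denotes the
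component of $z$ in a three-dimensional subspace, then
$\operatorname{div}_y(y\varpi^{-2-\alpha})\ge\frac12\varpi^{-2-\alpha}$.
Integration by parts and the Cauchy--Schwarz inequality give
\[
 \int\varpi^{-2-\alpha}w'^2\dd x'\lesssim
 \int\varpi^{-\alpha}|\nabla_\perp w'|^2\dd x' .
\]
By \eqref{eq:B}, therefore,
$\int_0^1\iint\varpi^{-2-\alpha}e\,w'^2\lesssim I$. Sums over
$\rho\in\{r,2r,4r,\dots\}$ satisfy, uniformly in $\alpha$,
\begin{gather*}
 \sum_\rho\rho^{-\alpha}\one_{|z|\le\rho}\gtrsim\alpha^{-1}\varpi^{-\alpha},\qquad
 \sum_\rho\rho^{-\alpha}\one_{\rho<|z|\le2\rho}\lesssim\varpi^{-\alpha},\\
 \sum_\rho\rho^{-2-\alpha}\one_{|z|\le2\rho}\lesssim\varpi^{-2-\alpha}.
\end{gather*}
Multiply \eqref{eq:hole} by $\rho^{-\alpha}$ and sum, using
$\nu(\rho)\lesssim E^2$ for $\rho>1$. We get
$\alpha^{-1}I\lesssim I+\alpha^{-1}E^2$. For a small absolute $\alpha$ this
means $I\lesssim E^2$, and the lemma follows from \eqref{eq:B}.
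\end{proof}

The second lemma has the right dependence on $E$, but sees only one scale.

\begin{lem}\label{lem:spread}
Let $E\ge1$ and $w\in\cW(E)$, and let $\ell$ be the power of two with
$\ell\le E^{-1/4}<2\ell$. If $U\subset[0,1]^5$ is a union of dyadic cubes of
side $\ell$, then $\int_Uw^4\dd x\dd t\lesssim E|U|^{1/5}$.
\end{lem}

\begin{proof}
Let $\mathsf m=\operatorname{diag}(-1,1,1,1,1)$ and $b=(-w_t,\nabla w)$, so
that $\mathsf T=b\otimes b+\cL\mathsf m$. We claim that
\begin{equation}\label{eq:pos}
 \mathsf T(\zeta,\zeta)\ge\cL\,|\mathsf m(\zeta,\zeta)|\qquad
 \text{for all }\zeta\in\R^5 .
\end{equation}
This is clear if $\mathsf m(\zeta,\zeta)\ge0$. For timelike $\zeta$, the
reversed Cauchy--Schwarz inequality gives
$(b\cdot\zeta)^2\ge(w_t^2-|\nabla w|^2)|\mathsf m(\zeta,\zeta)|
\ge2\cL|\mathsf m(\zeta,\zeta)|$, and \eqref{eq:pos} follows.

Take $\eta=\eta_0^4$ with $\eta_0\in C_c^\infty(\R^5)$, $\int\eta=1$ and
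$\eta>0$ on $[-1,1]^5$. Put $\eta_\ell=\ell^{-5}\eta(\cdot/\ell)$ and
$\Pi=\eta_\ell*w^4$. Since $|\Box\eta|\lesssim\eta^{1/2}$, we have
$|\eta_\ell*\Box(w^2)|\lesssim\ell^{-2}\Pi^{1/2}$. Thus \eqref{eq:lag} gives
\[
 \eta_\ell*\cL\ge\tfrac18\Pi-\varkappa,\qquad
 \varkappa=C\ell^{-4}+\eta_\ell*|wg| .
\]
By \eqref{eq:pos}, the matrix
$\mathsf A=\eta_\ell*\mathsf T+\varkappa\,\mathrm{Id}$ satisfies
$\mathsf A\ge\pm\frac18\Pi\,\mathsf m$ for both signs. It is therefore positive
semidefinite. Diagonalizing the two forms simultaneously shows that
$\det\mathsf A\ge(\Pi/8)^5$.

Let $\chi\ge0$ be a fixed cutoff equal to one on $[0,1]^5$. By
\eqref{eq:cons}, with the integral taken over a fixed bounded set,
\[
 \|\operatorname{Div}(\chi\mathsf A)\|_{L^1}\lesssim
 \int e+|g||\partial w|+\ell^{-4}+\ell^{-1}|wg|\dd x\dd t\lesssim E .
\]
Here we used that the local $L^2_x$ norm of $w$ is $O(E^{1/4})$.
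Theorem~\ref{thm:Serre} now gives $\int_{[0,1]^5}\Pi^{5/4}\lesssim E^{5/4}$.
Since $\int_Uw^4\lesssim\int_U\Pi$, H\"older's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tail}]
For $0<r\le1$ and $U\subset\R^5$ let
\[
 J(r,U)=\int_Uw^4(t,x)\min\Big\{1,\int_{|x'-x|\le r}e(t,x')\dd x'\Big\}\dd x\dd t .
\]
Consider a space-time cube $Q$ of side $\ell$ with time interval
$[t_0,t_0+\ell]$. Let $B$ be the ball of radius $10\ell$ about its spatial
center, and put
\[
 \Lambda_Q=\int_Be(t_0)\dd x+\|g\|_{L^1([t_0,t_0+\ell],L^2(B))}^2 .
\]
By Minkowski's inequality, $\sum\Lambda_Q\lesssim E$ when the sum runs over the
dyadic cubes of side $\ell$ with a given time interval.

Cut off the data at time $t_0$ smoothly to $B$, and restrict $g$ to
$[t_0,t_0+\ell]\times B$. We have
$\ell^{-2}\int_Bw^2(t_0)\lesssim\Lambda_Q^{1/2}$. So Lemma~\ref{lem:det} gives
a solution which, after a translation, belongs to
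$\cW(C\Lambda_Q+C\Lambda_Q^{1/2})$, and which agrees with $w$ within spatial
distance $\ell$ of $Q$. Rescaling Lemma~\ref{lem:pairs}, we find
\begin{equation}\label{eq:JQ}
 J(r,Q)\lesssim\ell\,(r/\ell)^\alpha(\Lambda_Q+\Lambda_Q^2)\qquad(r\le\ell).
\end{equation}

Now take $\ell$ as in Lemma~\ref{lem:spread}, and let $r\le\ell$ and
$\Lambda\ge1$. The dyadic cubes of side $\ell$ in $[0,1]^5$ with
$\Lambda_Q>\Lambda$ have total volume $O(\ell^4E/\Lambda)=O(1/\Lambda)$. Use
Lemma~\ref{lem:spread} on these cubes and \eqref{eq:JQ} on the others. With the
choice $\Lambda=(\ell/r)^{5\alpha/6}$ we get
\begin{equation}\label{eq:Junit}
 J(r,[0,1]^5)\lesssim E\Lambda^{-1/5}+E\Lambda(r/\ell)^\alpha
 \lesssim E(E^{1/4}r)^{\alpha/6}.
\end{equation}
The final bound is trivial for $r>\ell$.

Next, tile $[0,1]\times\R^4$ with unit cubes $Q$. If $\Lambda_Q\le1$, use
\eqref{eq:JQ}. Otherwise apply \eqref{eq:Junit} to the localized solution,
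which belongs to $\cW(C\Lambda_Q)$. In both cases
$J(r,Q)\lesssim\Lambda_Q(E^{1/4}r)^{\alpha/6}$. Hence
\begin{equation}\label{eq:Jall}
 J(r,[0,1]\times\R^4)\lesssim E(E^{1/4}r)^{\alpha/6}.
\end{equation}

Finally, we may assume $K\ge8$ and take $r=8/K$. At a fixed time, tile $\R^4$
with cubes $Q'$ of side $r/2$. Put $e_{Q'}=\int_{Q'}e$ and
$\pi_{Q'}=\int_{Q'}w^4\le4e_{Q'}$. If $e_{Q'}\le1$, the mean of $w$ over $Q'$
is at most $K/2$ in absolute value. The Sobolev--Poincar\'e inequality then
bounds $\int_{Q'\cap\{|w|>K\}}w^4$ by a multiple of
$\min\{e_{Q'}^2,\pi_{Q'}\}$. So for every value of $e_{Q'}$,
\[
 \int_{Q'\cap\{|w|>K\}}w^4\dd x\lesssim
 e_{Q'}^{1/2}\big(\min\{1,e_{Q'}\}\pi_{Q'}\big)^{1/2}.
\]
Sum over $Q'$ and integrate in time. The Cauchy--Schwarz inequality and
\eqref{eq:Jall} give the proposition with $c=\alpha/12$.
\end{proof}

\section{Probabilistic estimates}\label{sec:prob}

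Let $f^\om$ be a Gaussian datum of regularity $-\eps$, where $0<\eps<10^{-3}$.
We set
\[
 \kappa=40\eps,\qquad\beta=\tfrac1{100},
\]
and consider times $t\ge0$. Constants may depend on $\eps$, $\varrho$ and the
constants in Definition~\ref{de:data}, but not on $\delta$. We use without
further comment that all moments of a Gaussian polynomial of degree at most
three are comparable \cite{Ja}.

Let $\rho\ge1$ and $0\le a\le2$. We say that a random distribution $G$ is of
\emph{type $(b,\rho,a)$} if it is supported in $|x|\le\rho$ and
$\|\jb{G,\phi}\|_{L^2_\om}\le b\|\phi\|_{H^{-a}}$ for all $\phi$.

\begin{lem}\label{lem:type}
Let $G$ be of type $(b,\rho,a)$. Let $m$ be supported in $M/4\le|\xi|\le4M$,
with derivatives of order $n$ bounded by $C_nM^{-n}$. Then, for all $t$ and
$x$,
\[
 \jb t^{3/2}\|m(D)e^{\pm\imu t|\nabla|}G(x)\|_{L^2_\om}
 +\|m(D)G\|_{L^2_\om L^2_x}\lesssim b\rho^2M^{2-a}.
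\]
\end{lem}

\begin{proof}
Let $\chi$ be a cutoff at scale $\rho$ that equals one near the support of $G$.
Testing $G$ with $\chi e^{-\imu x\cdot\xi}$ gives
$\|\hat G(\xi)\|_{L^2_\om}\lesssim b\rho^2\jb\xi^{-a}$, which bounds the second
term. The kernel $\mathcal K$ of $m(D)e^{\pm\imu t|\nabla|}$ obeys the
stationary phase bound
\[
 |\mathcal K(y)|\lesssim M^4\jb{Mt}^{-3/2}\jb{M(|y|-|t|)}^{-5}.
\]
Its $L^2$ norm on any ball of radius $O(\rho)$ is thus
$O(M^2\rho^{3/2}\jb t^{-3/2})$; for $|t|\le1$ use Plancherel's theorem instead.
We can also write $\mathcal K=M^{-2}\Delta\tilde{\mathcal K}$, with
$\tilde{\mathcal K}$ a kernel of the same kind. It follows that
\[
 \|\chi\mathcal K(x-\cdot)\|_{H^{-a}}\lesssim M^{2-a}\rho^{3/2}\jb t^{-3/2}
\]
for $a=0$ and $a=2$, and then for all $a$ by interpolation.
\end{proof}

We apply the lemma to $\varrho_\delta*f^\om$. For the piece $P_1$ we use
instead that free waves with Schwartz data decay like $\jb t^{-3/2}$, together
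with their derivatives. This gives
\begin{equation}\label{eq:varF}
 \|P_{\le M}F_\delta(t,x)\|_{L^2_\om}\lesssim M^\eps\jb t^{-3/2}.
\end{equation}

For coefficients $G=(G_1,G_2,G_3)$ we write
$\|G\|_T=\sum_j\|G_j\|_{L^4([0,T],B^{-1/20}_{\infty,\infty})}$.

\begin{lem}\label{lem:Wick}
For $j=1,2,3$, the distribution $G_{j,\delta}(t)$ is of type
$(C\jb t^3,R+1+t,2-3\eps)$, and
\begin{equation}\label{eq:varG}
 \|P_MG_{j,\delta}(t,x)\|_{L^2_\om}\lesssim
 (M\jb t)^{30\eps}\jb t^{-3j/2}\big(1+|x|/\jb t\big)^{-5}.
\end{equation}
Moreover, there is $G$, independent of $\varrho$, with
$\EE\|G_\delta-G\|_T\to0$ for every $T$.
\end{lem}

\begin{proof}
By \eqref{eq:cov}, the map $\phi\mapsto\jb{F(t),\phi}$ is bounded from
$H^{-2+\eps}$ into the first Wiener chaos, with norm $O(\jb t)$. Up to a
constant factor, $\jb{G_{j,\delta}(t),\phi}$ is the Wick polynomial associated
with the image of the function
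$\int\phi(x)\prod_{i\le j}\varrho_\delta(x-y_i)\dd x$ under the $j$-th tensor
power of this map. Therefore
\begin{equation}\label{eq:tensor}
 \EE|\jb{G_{j,\delta}(t),\phi}|^2\lesssim\jb t^{6}
 \int|\hat\phi(\xi_1+\dots+\xi_j)|^2|\Theta|^2
 \prod_{i\le j}\jb{\xi_i}^{-4+2\eps}\dd\xi_i
\end{equation}
with $\Theta=\prod_i\hat\varrho(-\delta\xi_i)$. The $j$-fold convolution of
$\jb\xi^{-4+2\eps}$ is $O(\jb\xi^{-4+2j\eps})$. This proves the first claim.

For $G_{j,\delta}-G_{j,\delta'}$, possibly with two different mollifiers,
\eqref{eq:tensor} holds with
$|\Theta|\lesssim\max\{\delta,\delta'\}^\eps\prod_i\jb{\xi_i}^\eps$. So the
difference is of type $(C\jb t^3\max\{\delta,\delta'\}^\eps,R+1+t,2-6\eps)$.
Its projection $P_M$ is thus $O_T(\max\{\delta,\delta'\}^\eps M^{6\eps})$ in
$L^\infty_xL^2_\om\cap L^2_xL^2_\om$, and hence in $L^q_{\om,x}$ for every
$2\le q<\infty$. Bernstein's inequality with large $q$ gives the convergence.

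For $|x|\ge2(R+2+t)$, the bound \eqref{eq:varG} follows from the first claim
and the decay of the kernel of $P_M$. For the other $x$, take a dyadic
$M'\sim(M\jb t)^{10}$. By \eqref{eq:varF}, the $j$-th Wick power of
$P_{\le M'}F_\delta$ is pointwise $O((M'^\eps\jb t^{-3/2})^j)$ in $L^2_\om$.
What remains of $G_{j,\delta}$ obeys \eqref{eq:tensor} with a bounded $\Theta$
supported in $\max_i|\xi_i|\ge M'$. There we use
$\jb{\xi_i}^{-4+2\eps}\le M'^{-2}\jb{\xi_i}^{-2+2\eps}$ for the largest
frequency, and the resulting convolution is bounded. The remainder thus
contributes $O(\jb t^3M^2/M')=O(\jb t^{-7})$.
\end{proof}

From now on in this section we omit the index $\delta$. Two more families of
random fields are needed.

For $M\ge2$ write $P_MF=2\Re(e^{\imu t|\nabla|}f_M)$, where
$f_M=\frac12P_M(F(0)-\imu|\nabla|^{-1}\partial_tF(0))$. Fix
$\psi\in C_c^\infty((-1,1)^4)$ whose integer translates sum to one. For dyadic
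$\mu\in[M^{-1},2^{-5}]$, let $\cQ_{M,\mu}$ be the set of cubes $Q$ of side
$\mu M$, with centers $\xi_Q\in\mu M\Z^4$, for which
$\psi((\xi-\xi_Q)/\mu M)\chi_M(\xi)$ does not vanish identically. There are
$O(\mu^{-4})$ of them, and $|\xi_Q|\sim M$. We set
\[
 F_Q=\psi\Big(\frac{D-\xi_Q}{\mu M}\Big)e^{\imu t|\nabla|}f_M,\qquad
 F_Q^\flat=\frac{\partial F_Q}{|\xi_Q|}-\imu(1,\theta_Q)F_Q,\qquad
 \theta_Q=\frac{\xi_Q}{|\xi_Q|}.
\]
For $M\ge2^{10}$, $0\le t'\le M^\beta$ and $|k|\le2M^\beta$ we set
\[
 \Gamma_{j,M}(t',k)=\sup_{t\ge t'}\jb t^{4/3}
 \Big\|\frac{\sin((t-t')|\nabla|)}{|\nabla|}
 \big(e^{\imu k\cdot x}P_MG_j(t')\big)\Big\|_\infty .
\]

\begin{prop}\label{prop:prob}
There are random variables $Z=Z_\delta\ge1$ with
$\sup_\delta\EE Z_\delta<\infty$ such that
\begin{gather}
 \|P_MG_j\|_{L^4([n,n+1],L^p)}\le ZM^\kappa\jb n^{-4j/3+4/p},\label{eq:Z1}\\
 \int_0^{M^\beta}\|\Gamma_{j,M}(t',\cdot)\|_{L^2(|k|\le2M^\beta)}\dd t'
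 \le ZM^{-3/4},\label{eq:Z2}\\
 \|F_Q(t)\|_\infty+\mu^{-1}\|F_Q^\flat(t)\|_\infty\le Z(M\jb t)^\kappa\mu^2,
 \label{eq:Z3}\\
 \|P_MF(t)\|_{L^2\cap L^\infty}+M^{-1}\|\partial P_MF(t)\|_2\le ZM^\kappa\jb t
 \label{eq:Z4}
\end{gather}
for all integers $n\ge0$, all $t\ge0$, $2\le p\le\infty$, and all
$j,M,\mu$ and $Q\in\cQ_{M,\mu}$ as above.
\end{prop}

\begin{proof}
Let $q$ be large in terms of $\eps$. For each inequality, we bound the $q$-th
moment of the left-hand side, divide by the $q$-th power of the claimed bound,
and sum over the discrete parameters.

For \eqref{eq:Z1} with $p=2$ and $p=\infty$ we use \eqref{eq:varG} and, in the
second case, Bernstein's inequality from $L^q$. A factor
$M^{-10\eps+4/q}\jb n^{-1/6+30\eps+4/q}$ is left over, so the sum converges.
The other $p$ follow by interpolation.

Suprema are handled as follows. Let $H$ be a field whose values are Gaussian
polynomials of degree at most three. Suppose that on a unit time interval both
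$H$ and $M^{-1}\partial H$ are bounded by $b$ in $L^\infty_{t,x}L^2_\om$ and by
$bb'$ in $L^2_{t,x}L^2_\om$. Morrey's inequality on cubes of side $M^{-1}$ then
gives
\begin{equation}\label{eq:sup}
 \big\|\sup_{t,x}|H|\big\|_{L^q_\om}\lesssim_qb\,(M^5b'^2)^{1/q}.
\end{equation}

For $F_Q$ and $\mu^{-1}F_Q^\flat$ we can take $b\sim\mu^2M^\eps$, by
\eqref{eq:cov} and Plancherel's theorem. By Lemma~\ref{lem:type} we can take
$b'\sim\mu^{-2}\le M^2$. For each $M$ there are $O(M^4)$ pairs $(\mu,Q)$, so
\eqref{eq:Z3} follows. The $L^2$ bounds in \eqref{eq:Z4} follow from the
estimate for $\hat G$ in the proof of Lemma~\ref{lem:type}. The $L^\infty$
bound follows from \eqref{eq:Z3} with $\mu=2^{-5}$, or from Bernstein's
inequality if $M<2^5$.

For \eqref{eq:Z2}, fix $t'$ and $k$. By Lemma~\ref{lem:Wick},
$e^{\imu k\cdot x}G_j(t')$ is of type $(CM^{5\beta},CM^\beta,2-3\eps)$. Apply
Lemma~\ref{lem:type} with $m=M\chi_M(\xi-k)/|\xi|$. On the interval
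$t-t'\in[n,n+1]$ we may then use \eqref{eq:sup} with
$b\sim M^{-1+7\beta+3\eps}\jb n^{-3/2}$ and $b'\sim\jb n^{3/2}$. Since
$\jb t\lesssim M^\beta\jb n$, summation in $n$ gives
$\|\Gamma_{j,M}(t',k)\|_{L^q_\om}\lesssim M^{-1+10\beta}$. The integrations in
$k$ and $t'$ cost $M^{3\beta}$, and $-1+13\beta<-\frac34$.
\end{proof}

\section{Almost sure scattering}\label{sec:scatter}

By time reversal we work on $t\ge0$, and we restrict $\cX_T$ to $[0,T]$. We
begin with uniqueness and stability.

\begin{lem}\label{lem:stab}
Let $v,v'\in\cX_T$ solve \eqref{eq:forced} with the same data and with
coefficients $G$ and $G'$ supported in $|x|\le R+1+T$. Then
\[
 \|v-v'\|_{L^{10/3}_{t,x}\cap L^\infty_tH^{1/2}}
 +\|\partial_t(v-v')\|_{L^\infty_tH^{-1/2}}\le C\|G-G'\|_T,
\]
where $C$ depends only on $R$, $T$ and upper bounds for $\|G\|_T$,
$\|v\|_{\cX_T}$ and $\|v'\|_{\cX_T}$.
\end{lem}

\begin{proof}
The difference $b=v-v'$ has zero data. Hence it lies in $L^\infty_tH^{1/2}$
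and, being in $L^5_{t,x}$, also in $L^{10/3}_{t,x}$. It satisfies
\[
 -\Box b=(v^2+vv'+v'^2)b+G_1(v+v')b+G_2b+\sum_j(G_j-G_j')v'^{3-j}.
\]
On an interval $I$, the first term is bounded in $L^{10/7}_{t,x}$ by a multiple
of $(\|v\|_{L^5_{t,x}}^2+\|v'\|_{L^5_{t,x}}^2)\|b\|_{L^{10/3}_{t,x}}$. By
Lemma~\ref{lem:product}, the next two terms are bounded in $L^1_tH^{-1/2}$ by
$C|I|^{1/4}\|b\|_{L^{10/3}_{t,x}\cap L^\infty_tH^{1/2}}$, and the sum is
bounded by $C\|G-G'\|_T$. Divide $[0,T]$ into a controlled number of intervals
on which the first three terms can be absorbed, and iterate \eqref{eq:Str}.
\end{proof}

The main step is a bound for the smooth problems that depends on their
coefficients only through $Z$.

\begin{prop}\label{prop:apriori}
Let $\eps>0$ be a sufficiently small absolute constant. Let $F$ be a smooth
free wave and $G_1=3F$, and let $G_2,G_3$ be smooth. Assume that all three are
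supported in $|x|\le R+1+t$ and that \eqref{eq:Z1}--\eqref{eq:Z4} hold. Then
for $(v_0,v_1)\in\dot H^1\times L^2$ the solution of \eqref{eq:forced} exists
on $[0,\infty)$, and
\[
 \|v\|_{L^3_tL^6_x}+\|v\|_{L^5_{t,x}}+\|\Box v\|_{L^1_tH^{-1/2}}
 \le C\big(Z,R,\|(v_0,v_1)\|_{\dot H^1\times L^2}\big).
\]
\end{prop}

\begin{proof}
The coefficients are smooth. The usual contraction argument therefore gives a
solution of finite energy on a maximal interval $[0,T_+)$, with
$\|v\|_{L^3_tL^6_x}=\infty$ if $T_+<\infty$.

Let $c$ be the exponent in Proposition~\ref{prop:tail} and $A=\lceil8000/c\rceil$.
We choose $\gamma>0$ small in terms of $c$, and then $\eps$ so small that
$A\kappa\le\gamma/100$. Implicit constants may depend on these numbers, on $Z$,
on $R$ and on the norm of the data. Last, we take a power of two $E$ that is
large compared with all implicit constants. We write $a\lessapprox b$ if
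$a\le E^{C\gamma}b$ with an absolute constant $C$. Put
\[
 K=E^{0.3},\qquad N\sim E^{0.49},\qquad T=E^\gamma,\qquad L=E^{4\gamma},\qquad
 \mu\sim E^{-6\gamma},
\]
with $N$ and $\mu$ dyadic. Finally, let
\[
 D(t)=\max\{E^2,t\},\qquad M(t)=D(t)^A .
\]

\emph{Step 1: The ansatz.} Let $\chi(t,x)$ be a cutoff at spatial scale
$\sim\jb t$, with $0\le\chi\le1$, that equals one for $|x|\le R+1+t$. Put
$h_1=v^2$, $h_2=\chi v$ and $h_3=\chi$, so that $G_jv^{3-j}=G_jh_j$. Let
$G_j^\lo=\sum_{M\le M(t)}P_MG_j$ and $F^\lo=\frac13G_1^\lo$.

We first remove the highest frequencies. Let $X=\sum_{j,M}X_{j,M}$, where
$X_{j,M}$ has zero data and
\[
 \Box X_{j,M}=-\one_{M>M(t)}\,P_MG_j\cdot P_{\le M^\beta}h_j .
\]
Then $z=v-X$ satisfies
\begin{equation}\label{eq:z}
 \Box z+v^3+\sum_jG_j^\lo h_j+\cR=0,\qquad
 \cR=\sum_j\sum_{M>M(t)}P_MG_j\cdot P_{>M^\beta}h_j .
\end{equation}

On $[0,T]$ we have $M(t)=E^{2A}$, so $F^\lo$ is a free wave there. On this
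interval we correct its phases. Let $Q$ run through the sets $\cQ_{M,\mu}$ with
$N<M\le E^{2A}$. Define real functions $V$, $\Phi_Q$ and $\phi_Q$ by
\begin{equation}\label{eq:Phi}
 \begin{gathered}
 V=3\min\{z^2,K^2\},\qquad \phi_Q=\frac{\Phi_Q}{2|\xi_Q|},\\
 (\partial_t-\theta_Q\cdot\nabla+L^{-1}|\nabla|)\Phi_Q=V,\qquad\Phi_Q(0)=0 .
 \end{gathered}
\end{equation}
We set
\begin{gather*}
 \tilde F=2\Re\sum_Qe^{\imu\phi_Q}F_Q,\\
 Y=\tilde F-F^\lo=2\Re\sum_Q(e^{\imu\phi_Q}-1)F_Q-P_{\le N}F .
\end{gather*}
Let $w=z-Y$ for $t\le T$ and $w=z$ for $t>T$. On each of these two intervals
put $g=\Box w+w^3$.

All these functions are defined explicitly in terms of $v$. Since the $G_j$ are
smooth, $X$, $z$ and $w$ have finite energy, and $g$ is locally in
$L^1_tL^2_x$; for $\Box\tilde F$ this follows from the computation in Step~4.
By continuity, it is enough to assume for some $t_*<T_+$ that
\begin{equation}\label{eq:boot}
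 \sup_{[0,t_*]}\|X\|_4\le1,\qquad
 \|g\|_{L^1(I_1,L^2)}\le E^{1/2},\qquad\|g\|_{L^1(I_2,L^2)}\le E,
\end{equation}
and to improve each bound by a factor two. Here $I_1=[0,\min\{T,t_*\}]$ and
$I_2=(T,t_*]$, which may be empty.

\emph{Step 2: First consequences.} Let $B=|F^\lo|+\sum_Q|F_Q|$. By
\eqref{eq:Z3} and \eqref{eq:Z4}, on $I_1$ we have
\begin{equation}\label{eq:Bsize}
 |Y|+|\tilde F|\lesssim B,\qquad\|B\|_{L^2\cap L^\infty}\lessapprox1,\qquad
 \|\partial F_Q\|_\infty\lessapprox|\xi_Q| .
\end{equation}
At $t=0$ we have $X=\partial_tX=0$, $\phi_Q=0$ and
$\partial_t\phi_Q=V/(2|\xi_Q|)$. Thus $\|\partial w(0)\|_2\lessapprox N$ and
$\|w(0)\|_4\lessapprox1$, so $\cE(w(0))\le E$. By \eqref{eq:boot} and
Lemma~\ref{lem:det}, $w|_{I_1}$ extends to an element of $\cW(2E)$. In
particular $\|z\|_4\lesssim E^{1/4}$ and $\|V\|_2\lesssim E^{1/2}$ on $I_1$.

Let $b=\sup_{I_1}\|\partial z\|_2<\infty$. Then $\|\partial V\|_2\lesssim Kb$.
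The evolution in \eqref{eq:Phi} is a contraction on every $L^p$, so
\[
 \|\Phi_Q\|_\infty\lesssim TK^2,\qquad\|\Phi_Q\|_2\lesssim TE^{1/2},\qquad
 \|\partial\Phi_Q\|_2\lesssim E^{1/2}+TKb .
\]
The second formula for $Y$ and \eqref{eq:Bsize} give
$\|\partial Y\|_2\lessapprox E^{1/2}+KN^{-1}b$. Since $z=w+Y$ and
$K/N\sim E^{-0.19}$, we conclude that
\begin{equation}\label{eq:dz}
 \|\partial z\|_2\lessapprox E^{1/2},\qquad
 \|\partial V\|_2\lessapprox KE^{1/2}\qquad\text{on }I_1 .
\end{equation}
If $I_2\ne\emptyset$, then $\cE(z(T))\le E^2$, and $w|_{I_2}$ extends to a time
translate of an element of $\cW(2E^2)$. On all of $[0,t_*]$ we therefore have
\begin{equation}\label{eq:vsize}
 \|v\|_4^2+\|\partial z\|_2\lesssim E .
\end{equation}

\emph{Step 3: The highest frequencies.} If $M>M(t)$, then $t\le M^\beta$ and
$\|h_j(t)\|_2\lesssim D(t)^2\le M^\beta$. Write $P_{\le M^\beta}h_j$ as a
Fourier integral and apply the Cauchy--Schwarz inequality in the frequency.
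Then \eqref{eq:Z2} gives
$\|X_{j,M}(t)\|_\infty\lesssim M^{-3/4+\beta}\jb t^{-4/3}$. By \eqref{eq:Z1} we
have $\|\Box X_{j,M}\|_{L^1_tL^2_x}\lesssim M^{\kappa+\beta}$, and $X_{j,M}$
has frequencies of size $M$. Summing over $M>E^{2A}$, we find on $[0,t_*]$ that
\begin{equation}\label{eq:X}
 \jb t^{4/3}\|X(t)\|_\infty+\|X(t)\|_{H^{1/2}}+\|\Box X\|_{L^1_tH^{-1/2}}\le E^{-1}.
\end{equation}
This improves the first bound in \eqref{eq:boot}.

Next we estimate $\cR$. Let $I$ be the intersection of $[n,n+1]$ with $I_1$ or
$I_2$. Put $D=D(n)$, and let $\Lambda=M^\beta$ with $M>M(n)$. We claim that
\begin{equation}\label{eq:hreg}
 \|P_{>\Lambda}h_j\|_{L^2(I,L^2)}\lesssim D\Lambda^{-c/8}.
\end{equation}
By \eqref{eq:vsize} and \eqref{eq:X}, the $L^2_x$ norms of $\Delta_yv$,
$\Delta_yh_2$ and $\Delta_yh_3$ are $O(D(|y|+|y|^{1/2}))$. This settles
$j=2,3$. For $j=1$, let $k=\Lambda^{1/4}$ and note that $k\ge2\|v-w\|_\infty$.
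The same bound on $\Delta_yv$ gives
$\|P_{>\Lambda}\min\{v^2,k^2\}\|_2\lesssim kD\Lambda^{-1/2}$. The rest of $v^2$
is at most $4w^2\one_{|w|>k/2}$. By Proposition~\ref{prop:tail}, its norm in
$L^2(I,L^2)$ is $O(Dk^{-c/2})$. This proves \eqref{eq:hreg}.

Since $\kappa\le c/1600$, it follows from \eqref{eq:Z1} and \eqref{eq:hreg}
that
\[
 \|\cR\|_{L^1(I,L^2)}\lesssim\sum_{M>D^A}DM^{\kappa-c/800}\lesssim D^{-4}.
\]
Summation over $n$ yields
\begin{equation}\label{eq:R}
 \|\cR\|_{L^1([0,t_*],L^2)}\le1 .
\end{equation}

\emph{Step 4: The interval $I_1$.} In this step $\|\cdot\|$ denotes the norm of
$L^2(I_1\times\R^4)$. We have $v=w+\tilde F-F^\lo+X$, and hence
\[
 v^3+3F^\lo v^2=w^3+3(\tilde F+X)w^2+O\big((B+|X|)^2|w|+(B+|X|)^3\big).
\]
Insert this into \eqref{eq:z} and use $\Box Y=\Box\tilde F$. We obtain
\begin{equation}\label{eq:g}
 -g=(\Box+V)\tilde F+(3w^2-V)\tilde F+g_0,\qquad
 \|g_0\|_{L^1_tL^2_x}\lessapprox E^{1/4}.
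\end{equation}
The term $g_0$ collects $3Xw^2$, the $O$-term, $G_2^\lo h_2$, $G_3^\lo h_3$ and
$\cR$. Its bound follows from \eqref{eq:Bsize}, \eqref{eq:X}, \eqref{eq:Z1} and
\eqref{eq:R}.

For the second term in \eqref{eq:g}, note that
$|3w^2-V|\le3w^2\one_{|w|>K}+6K|Y|$. Proposition~\ref{prop:tail} and
\eqref{eq:Bsize} give
\begin{equation}\label{eq:large}
 \|(3w^2-V)\tilde F\|_{L^1_tL^2_x}\lessapprox E^{1/2-c/40}+E^{0.3}.
\end{equation}

For the first term we use $\Box F_Q=0$ and \eqref{eq:Phi}. Writing
$F_Q^\flat=(F^\flat_{Q,0},F^\flat_{Q,x})$, we compute
\begin{equation}\label{eq:WKB}
 \begin{aligned}
 e^{-\imu\phi_Q}(\Box+V)(e^{\imu\phi_Q}F_Q)
 &=L^{-1}(|\nabla|\Phi_Q)F_Q
 +\imu\big(\partial_t\Phi_Q\,F^\flat_{Q,0}-\nabla\Phi_Q\cdot F^\flat_{Q,x}\big)\\
 &\quad+\big(\imu\Box\phi_Q-(\partial_t\phi_Q)^2+|\nabla\phi_Q|^2\big)F_Q .
 \end{aligned}
\end{equation}
Extend $V$ by zero outside $I_1$. The operator $V\mapsto L^{-1}|\nabla|\Phi_Q$
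is then a space-time Fourier multiplier, and its symbol has modulus
\[
 m_Q(\tau,\xi)=\big(1+L^2|\xi|^{-2}(\tau-\theta_Q\cdot\xi)^2\big)^{-1/2}\le1 .
\]
Together with the equation for $\Phi_Q$ and \eqref{eq:dz}, this gives
\[
 \|\partial\Phi_Q\|\lesssim L\|V\|,\qquad
 \|\partial^2\Phi_Q\|\lesssim L\|\partial V\|\lessapprox KE^{1/2}.
\]
From the inequality
$\|\nabla\Phi\|_4^2\lesssim\|\Phi\|_\infty\|\nabla^2\Phi\|_2$, the $L^4$ bound
for the Riesz transforms, and the equation, we further get
\[
 \|\partial\Phi_Q\|_{L^4_{t,x}}^2+\||\nabla|\Phi_Q\|_{L^4_{t,x}}^2
 \lessapprox K^3E^{1/2}.
\]
Note that $(K/N+K^3/N^2)E^{1/2}\lesssim E^{0.42}$. The sum over $Q$ of the last
term in \eqref{eq:WKB} is therefore $\lessapprox E^{0.42}$ in the norm
$\|\cdot\|$.

The other two terms of \eqref{eq:WKB} require orthogonality. Fix $M$, and let
$b_Q$ be one of $F_Q$ and the components of $F^\flat_Q$. For any functions
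$a_Q$, the products $(P_{\le\mu M}a_Q)b_Q$ have boundedly overlapping Fourier
supports. Hence
\begin{equation}\label{eq:orth}
 \Big\|\sum_{Q\in\cQ_{M,\mu}}a_Qb_Q\Big\|\lesssim\max_Q\|b_Q\|_{L^\infty_{t,x}}
 \bigg(\Big(\sum_Q\|a_Q\|^2\Big)^{1/2}+\sum_Q\frac{\|\nabla a_Q\|}{\mu M}\bigg).
\end{equation}
We apply this with $a_Q=e^{\imu\phi_Q}L^{-1}|\nabla|\Phi_Q$ and with the
components of $e^{\imu\phi_Q}\partial\Phi_Q$. By the bounds just proved, the
last sum in \eqref{eq:orth} is $\lessapprox E^{0.42}$ in both cases.

It remains to use the distribution of the directions. A slab of width $\lambda$
meets the unit sphere in a set of measure $O(\lambda)$. Hence, for
$\lambda\ge\mu$, at most $O(\lambda\mu^{-4})$ cubes in $\cQ_{M,\mu}$ satisfy
$|\tau-\theta_Q\cdot\xi|\le\lambda|\xi|$. As $\mu\le L^{-1}$, summation over
dyadic $\lambda\ge L^{-1}$ gives $\sum_Qm_Q^2\lesssim L^{-1}\mu^{-4}$,
uniformly in $(\tau,\xi)$. Thus
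\[
 \mu^2\Big(\sum_Q\|L^{-1}|\nabla|\Phi_Q\|^2\Big)^{1/2}\lesssim L^{-1/2}\|V\|,
 \qquad
 \mu^3\Big(\sum_Q\|\partial\Phi_Q\|^2\Big)^{1/2}\lesssim\mu L\|V\| .
\]
We insert these bounds and \eqref{eq:Z3} into \eqref{eq:orth}, and sum over
$M\le E^{2A}$. Since $\|V\|\lesssim T^{1/2}E^{1/2}$, we get
\[
 \|(\Box+V)\tilde F\|_{L^1_tL^2_x}\lesssim
 (E^{2A}T)^\kappa\,T(L^{-1/2}+\mu L)E^{1/2}+E^{0.43}
 \lesssim E^{1/2-\gamma/2}.
\]
With \eqref{eq:g} and \eqref{eq:large}, and for $\gamma$ small in terms of $c$,
this improves the second bound in \eqref{eq:boot}.

\emph{Step 5: The interval $I_2$.} Here
$-g=(v^3-z^3)+\sum_jG_j^\lo h_j+\cR$. By \eqref{eq:vsize} and \eqref{eq:X}, the
first term is $O(1)$ in $L^1_tL^2_x$, and by \eqref{eq:R} so is $\cR$. For the
sum we use \eqref{eq:Z1} with $p=\infty,4,2$ for $j=1,2,3$, respectively. This
gives
\[
 \Big\|\sum_jG_j^\lo h_j\Big\|_{L^1(I_2,L^2)}\lesssim
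 E\sum_{n\ge T-1}M(n+1)^\kappa n^{-4/3}\lesssim E^{1+2A\kappa}T^{-1/4}
 \le E^{1-\gamma/5}.
\]
The third bound in \eqref{eq:boot} is improved as well.

\emph{Step 6: Conclusion.} We have shown that \eqref{eq:boot} holds for all
$t_*<T_+$. Lemma~\ref{lem:det} bounds $w$ in $L^3_tL^6_x\cap L^5_{t,x}$ on both
intervals. The same norms of $Y$ and $X$ are bounded by \eqref{eq:Bsize} and
\eqref{eq:X}. Hence $v$ is bounded in these norms, and $T_+=\infty$. Finally,
\eqref{eq:z}, \eqref{eq:Z1}, \eqref{eq:vsize} and \eqref{eq:R} bound $\Box z$
in $L^1_tL^2_x$, and \eqref{eq:X} bounds $\Box X$ in $L^1_tH^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $s_0=-\eps$ with $\eps$ from Proposition~\ref{prop:apriori}. A Gaussian
datum of regularity $s>s_0$ also has regularity $-\eps$. By
Propositions~\ref{prop:prob} and~\ref{prop:apriori}, the solutions $v_\delta$
are global and obey bounds that depend on $\delta$ and $\om$ only through
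$Z_\delta$. The linear flow preserves the norm $\|\partial\,\cdot\|_{H^{-1/2}}$,
so these bounds include the norm of $\cX_T$. By \eqref{eq:Z1}, they also
include $\|G_\delta\|_T$.

The variables $Z_\delta$ are bounded in probability. Lemmas~\ref{lem:Wick}
and~\ref{lem:stab} therefore show that $v_\delta$ is Cauchy in probability in
the norms of Lemma~\ref{lem:stab}, for every $T$. Let $v$ be the limit. This
proves (3).

Choose $\delta_n\to0$ such that $v_{\delta_n}$ and $G_{\delta_n}$ converge
almost surely on every bounded time interval. By Fatou's lemma,
$\liminf_nZ_{\delta_n}<\infty$ almost surely. Fix such an $\om$ and pass to a
subsequence along which $Z_{\delta_n}$ is bounded. Then $v\in\cX_T$ for all
$T$, and $v\in L^3_tL^6_x$ globally. The estimates in the proof of
Lemma~\ref{lem:stab} allow us to pass to the limit in \eqref{eq:forced}.
Uniqueness is the case $G=G'$ of that lemma. This proves (1).

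By the equation and Lemma~\ref{lem:product}, $\Box v$ is locally in
$L^1_tH^{-1/2}$. Its norm on $[0,\infty)$ is finite by
Proposition~\ref{prop:apriori} and lower semicontinuity. Let $\vec S(t)$ be the
linear flow on pairs, and put
\[
 v^+=(v_0,v_1)+\int_0^\infty\vec S(-t)(0,\Box v(t))\dd t .
\]
Duhamel's formula gives
$\|\partial(v(t)-S(t)v^+)\|_{H^{-1/2}}\lesssim
\|\Box v\|_{L^1([t,\infty),H^{-1/2})}\to0$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Fix a time $T_*$. Lift the data to $\R^d$ and multiply them by a cutoff that
equals one on a ball whose radius is large in terms of $T_*$. The resulting
Gaussian pair has compact support. It satisfies \eqref{eq:cov} with the spaces
$H^{-d/2-s}$ and $H^{1-d/2-s}$. By finite speed of propagation, $F_\delta$,
$\sigma_\delta$ and $u_\delta$ are unchanged on the domain of dependence of a
neighborhood of a period cell, up to time $T_*$. For $d=4$ the assertion
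therefore follows from Theorem~\ref{thm:main}.

For $d=3$ we need the bounds of Sections~\ref{sec:prob} and~\ref{sec:scatter}
on $[0,T_*]\times\R^3$ only, and constants may depend on $T_*$. The dimension
enters in four places.

First, no decay in time is required, so Plancherel's theorem replaces the
kernel bound in Lemma~\ref{lem:type}. The weight in \eqref{eq:tensor} becomes
$\jb\xi^{-3+2\eps}$, and it gives
$\|P_MG_{j,\delta}(t,x)\|_{L^2_\om}\lesssim M^{3\eps}\jb x^{-5}$ directly.
Proposition~\ref{prop:prob} follows for $t\le T_*$, with $\mu^{3/2}$ in place
of $\mu^2$ in \eqref{eq:Z3}.

Second, $\cQ_{M,\mu}$ now has $O(\mu^{-3})$ elements, and a slab of width
$\lambda$ still meets the sphere in measure $O(\lambda)$. The powers of $\mu$
in Step~4 therefore cancel as before. We take $E^\gamma\ge T_*$, so that $I_2$
is empty.

Third, the conclusion of Proposition~\ref{prop:tail} holds for the function $w$
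of the bootstrap argument. Indeed, \eqref{eq:boot} gives $\cE(w(t))\le4E$, and
integration in time gives $\|w(t)\|_2^2\lesssim E$. For a given initial time,
multiply the data of $w$ and the forcing term by a cutoff in a fourth variable
$x_4$ that equals one on $[-3,3]$. The resulting solution on $\R^4$ belongs to
$\cW(CE)$ after a translation. It coincides with $w$ for $|x_4|\le1$ during one
unit of time.

Fourth, the bounds for $w$ in $L^3_tL^6_x\cap L^5_{t,x}$ follow from Sobolev's
embedding.

Lemma~\ref{lem:stab} holds on $\R^3$ with the same proof. The convergence now
follows as in the proof of Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCD} H.~Bahouri, J.-Y.~Chemin and R.~Danchin, \emph{Fourier analysis
and nonlinear partial differential equations}, Springer, 2011.

\bibitem{BG} H.~Bahouri and P.~G\'erard, High frequency approximation of
solutions to critical nonlinear wave equations, \emph{Amer. J. Math.} 121
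(1999).

\bibitem{Bo} J.~Bourgain, Invariant measures for the 2D-defocusing nonlinear
Schr\"odinger equation, \emph{Comm. Math. Phys.} 176 (1996).

\bibitem{Br1} B.~Bringmann, Almost sure scattering for the energy critical
nonlinear wave equation, \emph{Amer. J. Math.} 143 (2021).

\bibitem{Br2} B.~Bringmann, Almost sure local well-posedness for a derivative
nonlinear wave equation, \emph{Int. Math. Res. Not.} (2021).

\bibitem{BDNY} B.~Bringmann, Y.~Deng, A.~Nahmod and H.~Yue, Invariant Gibbs
measures for the three dimensional cubic nonlinear wave equation,
\emph{Invent. Math.} 236 (2024).

\bibitem{BT} N.~Burq and N.~Tzvetkov, Probabilistic well-posedness for the
cubic wave equation, \emph{J. Eur. Math. Soc.} 16 (2014).

\bibitem{CCT} M.~Christ, J.~Colliander and T.~Tao, Ill-posedness for nonlinear
Schr\"odinger and wave equations, arXiv:math/0311048.

\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao,
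Global existence and scattering for rough solutions of a nonlinear
Schr\"odinger equation on $\R^3$, \emph{Comm. Pure Appl. Math.} 57 (2004).

\bibitem{DNY} Y.~Deng, A.~Nahmod and H.~Yue, Invariant Gibbs measures and
global strong solutions for nonlinear Schr\"odinger equations in dimension two,
\emph{Ann. of Math.} 200 (2024).

\bibitem{DL} B.~Dodson and S.~Looi, Quantitative scattering for the
energy-critical wave equation on asymptotically flat spacetimes,
arXiv:2509.12424.

\bibitem{DLM1} B.~Dodson, J.~L\"uhrmann and D.~Mendelson, Almost sure
scattering for the 4D energy-critical defocusing nonlinear wave equation with
radial data, \emph{Amer. J. Math.} 142 (2020).

\bibitem{DLM2} B.~Dodson, J.~L\"uhrmann and D.~Mendelson, Almost sure local
well-posedness and scattering for the 4D cubic nonlinear Schr\"odinger
equation, \emph{Adv. Math.} 347 (2019).

\bibitem{GLPS} F.~Golse, P.-L.~Lions, B.~Perthame and R.~Sentis, Regularity of
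the moments of the solution of a transport equation, \emph{J. Funct. Anal.} 76
(1988).

\bibitem{GKO} M.~Gubinelli, H.~Koch and T.~Oh, Paracontrolled approach to the
three-dimensional stochastic nonlinear wave equation with quadratic
nonlinearity, \emph{J. Eur. Math. Soc.} 26 (2024).

\bibitem{GKOT} M.~Gubinelli, H.~Koch, T.~Oh and L.~Tolomeo, Global dynamics for
the two-dimensional stochastic nonlinear wave equations, \emph{Int. Math. Res.
Not.} (2022).

\bibitem{Ja} S.~Janson, \emph{Gaussian Hilbert spaces}, Cambridge University
Press, 1997.

\bibitem{Na} K.~Nakanishi, Unique global existence and asymptotic behaviour of
solutions for wave equations with non-coercive critical nonlinearity,
\emph{Comm. Partial Differential Equations} 24 (1999).

\bibitem{OP} T.~Oh and O.~Pocovnicu, A remark on almost sure global
well-posedness of the energy-critical defocusing nonlinear wave equations in
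the periodic setting, \emph{Tohoku Math. J.} 69 (2017).

\bibitem{OPT} T.~Oh, O.~Pocovnicu and N.~Tzvetkov, Probabilistic local Cauchy
theory of the cubic nonlinear wave equation in negative Sobolev spaces,
\emph{Ann. Inst. Fourier} 72 (2022).

\bibitem{Po} O.~Pocovnicu, Almost sure global well-posedness for the
energy-critical defocusing nonlinear wave equation on $\R^d$, $d=4$ and $5$,
\emph{J. Eur. Math. Soc.} 19 (2017).

\bibitem{RT} I.~Rodnianski and T.~Tao, Global regularity for the
Maxwell--Klein--Gordon equation with small critical Sobolev norm in high
dimensions, \emph{Comm. Math. Phys.} 251 (2004).

\bibitem{Se1} D.~Serre, Divergence-free positive symmetric tensors and fluid
dynamics, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018).

\bib
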